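\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ddc}{dd^c}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\id}{{\rm Id}}
\newcommand{\inte}{{\rm int}}
\newcommand{\eps}{\varepsilon}

\title{Julia Sets and Fatou Components\\ of Quasi-hyperbolic H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
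Let $f$ be a quasi-hyperbolic complex H\'enon map. With no assumption on the Jacobian, we prove that the saddle periodic points of $f$ are dense in its Julia set, i.e. $J=J^*$, and that $f$ has no wandering Fatou component. This answers two questions of Bedford. More precisely, the interior of $K^+$ is the union of the basins of finitely many sinks if $f$ is dissipative, and it is empty otherwise. The main tool is a structural variety of measures, obtained by moving one of the two Green currents with affine automorphisms.
\end{abstract}

\section{Introduction}
A \textit{H\'enon map} is a finite composition $f$ of automorphisms of $\C^2$ of the form $(z_1,z_2)\mapsto(P(z_1)-bz_2,z_1)$, where $b\neq0$ and $P$ is a polynomial of degree at least $2$. We denote by $d$ the degree of $f$ and by $\Jac f$ its constant Jacobian. Let $K^+$ (resp. $K^-$) be the set of points with bounded forward (resp. backward) orbit, and set $K:=K^+\cap K^-$ and $J^\pm:=\partial K^\pm$. There are two natural Julia sets: $J:=J^+\cap J^-$, and the closure $J^*\subset J$ of the set of saddle periodic points.

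When $J$ is a hyperbolic set, Bedford and Smillie \cite{BS1} proved that $J=J^*$ and that $\inte K^+$ is a finite union of basins of sinks. In general there can be infinitely many sinks \cite{Buz} or wandering components of $\inte K^+$ \cite{BB}. The equality $J=J^*$ is delicate even under strong assumptions. The case where $J^*$ is hyperbolic was considered by Forn{\ae}ss \cite{For}, then by Guerini and Peters \cite{GP} when $|\Jac f|<d^{-2}$, and was settled by Dujardin \cite{Duj20}.

This paper is about the larger class of \textit{quasi-hyperbolic} maps, introduced in \cite{BS8}. They are the counterpart of the semi-hyperbolic polynomials of \cite{CJY}. Their stable and unstable manifolds may be tangent, and such a map is hyperbolic on $J^*$ exactly when there is no tangency \cite{BGS}. Examples with tangencies are found among real maps of maximal entropy. In \cite[Section 6]{List}, Bedford asks which features of the hyperbolic case survive, in particular whether a quasi-hyperbolic map satisfies $J=J^*$ (Question 21) and whether it is free of wandering Fatou components (Question 22). To our knowledge, the best result so far is due to Guerini and Peters \cite{GP}, who obtained $J=J^*$ under the additional hypothesis $|\Jac f|<d^{-2}$. We answer both questions in full.

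Some notation is needed for the statements. We write $\D_r$ for the disk of center $0$ and radius $r$ in $\C$, $\D:=\D_1$, and $E_\eps$ for the open $\eps$-neighborhood of a set $E\subset\C^2$. The Green functions of $f$ are $G^\pm:=\lim d^{-n}\log^+|f^{\pm n}|$. If $p$ is a saddle point, its unstable manifold is the image of an injective holomorphic immersion $\varphi_p\colon\C\to\C^2$, which is unique up to a rotation if we require
$$\varphi_p(0)=p\quad\text{and}\quad\max_{\overline\D}G^+\circ\varphi_p=1.$$
The stable manifold has a similar parametrization $\psi_p$, normalized with $G^-$. The map $f$ is \textit{quasi-hyperbolic} if the families $\{\varphi_p\}$ and $\{\psi_p\}$ are normal. We denote by $\Psi^u$ and $\Psi^s$ their closures, rotations included, and we define the compact sets
$$W^u_r:=\bigcup_{\varphi\in\Psi^u}\varphi(\overline\D_r),\qquad W^s_r:=\bigcup_{\psi\in\Psi^s}\psi(\overline\D_r).$$
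These are unions of local unstable and stable disks through the points of $J^*$. Our first result says that, near $J$, the sets $J^\pm$ contain nothing else.

\begin{theorem}\label{th-julia}
Let $f$ be a quasi-hyperbolic H\'enon map. For each $0<r\leq1$ there exists $\eps>0$ such that
$$J^+\cap(J^-)_\eps\subset W^s_r\quad\text{and}\quad J^-\cap(J^+)_\eps\subset W^u_r.$$
In particular, $J=J^*$.
\end{theorem}

A map which is hyperbolic on $J^*$ is quasi-hyperbolic, so this also gives a new proof of the theorem of \cite{Duj20}. The second result describes the Fatou set. Recall that $\inte K^+$ is always empty when $|\Jac f|>1$.

\begin{theorem}\label{th-fatou}
Let $f$ be a quasi-hyperbolic H\'enon map.
\begin{itemize}
\item[1)] If $|\Jac f|<1$ then $f$ has finitely many sinks and $\inte K^+$ is the union of their basins.
\item[2)] If $|\Jac f|=1$ then $K^+$ and $K^-$ have empty interior.
\end{itemize}
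In particular, $f$ has no wandering Fatou component.
\end{theorem}

Hence the global picture is the one found in \cite{BS1} for hyperbolic maps.

\begin{corollary}\label{cor-global}
Let $f$ be quasi-hyperbolic with $|\Jac f|\leq1$ and let $\mathcal S$ be the union of its attracting cycles, a finite set. Then $J$ is locally maximal, the non-wandering set of $f$ is $J^*\cup\mathcal S$, and
$$J^+=\bigcup_{\psi\in\Psi^s}\psi(\C),\qquad J^-=\mathcal S\cup\bigcup_{\varphi\in\Psi^u}\varphi(\C).$$
\end{corollary}

The difficulty in Theorem \ref{th-julia} is that a stable manifold could come back close to $J^-$ without meeting it. We exclude this with an idea that Taflin used to study attracting sets of $\Pb^k$ \cite[Sections 2.2, 3.3 and 5.1]{Taf}, building on the structural varieties of Dinh and Sibony \cite{DS}. One moves a current by all the automorphisms close to the identity. The mass is constant in this family, while the average of the family is strictly positive on a whole neighborhood of the initial support. Information at the center of the family thus becomes information on supports.

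Here we move the Green current $T^-$ and intersect it with $T^+$. This gives a family of probability measures $T^+\wedge\sigma_*T^-$. For $\sigma=\id$, all the mass is accounted for by homoclinic points. When $\sigma$ varies, quasi-hyperbolicity allows us to follow each of these points inside a small stable disk. No mass is left for other intersections, and strict positivity gives the result. For Theorem \ref{th-fatou}, we then show that the stable disks which shadow a given orbit form a set of very small transverse dimension, too small to bound a Fatou component.

Section \ref{sec-basic} collects the properties of Green currents and of the families $\Psi^{u}$, $\Psi^{s}$ that we need. Theorem \ref{th-julia} is proved in Section \ref{sec-julia}. Section \ref{sec-shadow} contains the dimension estimate. In Section \ref{sec-fatou} we deduce Theorem \ref{th-fatou} and Corollary \ref{cor-global}, and we list some open questions.

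\section{Basic facts about H\'enon maps and quasi-hyperbolicity}\label{sec-basic}
The first part of this section recalls classical results. The second one contains elementary consequences of the compactness of $\Psi^u$ and $\Psi^s$. Most of them appear in some form in \cite{BS8,BGS}, and we include proofs in order to have the exact statements used later.

\subsection{Green currents}
The following facts hold for every H\'enon map, as do the ones obtained by exchanging $f$ and $f^{-1}$.
\begin{itemize}
\item[(H1)] \cite{BS1,Sib} The functions $G^\pm$ are continuous, non-negative and plurisubharmonic, with $G^\pm\circ f^{\pm1}=dG^\pm$ and $K^\pm=\{G^\pm=0\}$. The current $T^\pm:=\ddc G^\pm$ has support $J^\pm$ and mass $1$ in $\Pb^2$. The probability measure $\mu:=T^+\wedge T^-$ has support $J^*$ \cite{BLS}. The sets $K^\pm$ contain no line, and their closures meet the line at infinity at two distinct points. The set $K$ is compact and attracts the compact subsets of $K^+$ uniformly. In particular, $(f^n)_{n\geq0}$ is locally equicontinuous on $\inte K^+$.
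\item[(H2)] \cite{FM} If $|\Jac f|<1$ then $K^-=J^-$. If $|\Jac f|=1$ then $\inte K^+=\inte K^-=\inte K$.
\item[(H3)] \cite{BS3} If $M$ is a locally closed complex curve and $\chi\geq0$ is a test function on $M$, then $d^{-n}(f^n)_*(\chi[M])$ converges to $cT^-$, where $c=\int\chi\,T^+\wedge[M]$. By positivity, the same is true for continuous $\chi\geq0$ with compact support.
\item[(H4)] If $p$ is a saddle point then $W^u(p)\subset J^-$ \cite{BS2} and $W^s(p)\cap W^u(p)\subset J^*$ \cite[Section 9]{BLS}. A disk on which $G^+$ is not harmonic meets $W^s(p)$ \cite[Lemma 5.1]{DL}. Hence $\varphi_p$ maps the support of $\ddc(G^+\circ\varphi_p)$ into $J^*$.
\end{itemize}

\subsection{Stable and unstable curves}
From now on $f$ is quasi-hyperbolic. So is each of its iterates, with the same families $\Psi^u$ and $\Psi^s$. Every statement on $\Psi^u$ below has an analogue for $\Psi^s$, with $f^{-1}$ in place of $f$.

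For a saddle point $p$ we have $f\circ\varphi_p(\zeta)=\varphi_{f(p)}(\lambda_p\zeta)$. By \cite[Theorem 1.2]{BS8}, normality is equivalent to the existence of $\kappa>1$ such that $|\lambda_p|\geq\kappa$ for all $p$. We choose the same $\kappa$ for $f$ and $f^{-1}$. We also fix $L\geq1$ such that all elements of $\Psi^u\cup\Psi^s$ are $L$-Lipschitz on $\overline\D_2$. We say that $\varphi$ is \textit{based at} the point $\varphi(0)$.

\begin{lemma}\label{le-basic}
The base points of the elements of $\Psi^u$ are exactly the points of $J^*$. Let $\varphi\in\Psi^u$.
\begin{itemize}
\item[1)] For $n\in\Z$ we have $f^n\circ\varphi(\zeta)=\varphi_n(\lambda_n\zeta)$ with $\varphi_n\in\Psi^u$. If $n\geq0$ then $|\lambda_n|\geq\kappa^n$ and $|\lambda_{-n}|\leq\kappa^{-n}$. In particular, $f^{-n}\circ\varphi$ is $L\kappa^{-n}$-Lipschitz on $\overline\D$.
\item[2)] $\varphi(\C)\subset J^-$, and $G^+\circ\varphi$ does not vanish identically near $0$.
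\item[3)] Both coordinates of $\varphi$ are non-constant.
\end{itemize}
\end{lemma}
\begin{proof}
The assertion on base points is clear, and the normalization $\max_{\overline\D}G^+\circ\varphi=1$ passes to the limit. The numbers $\lambda_p$ are bounded. Otherwise, as $G^+\circ\varphi_{f(p)}\leq d$ on $\D_{|\lambda_p|}$, some $G^+\circ\varphi$ would be bounded on $\C$, hence constant, whereas it takes the values $0$ and $1$. So 1) follows by taking limits.

The inclusion in 2) comes from (H4). If $G^+\circ\varphi$ vanished on $\D_r$ then $G^+\circ\varphi_n$ would vanish on $\D_{\kappa^nr}$, contradicting the normalization for large $n$. Finally, if a coordinate of $\varphi$ were constant then $\varphi(\C)$ would be dense in a line, and this line would lie in $K^-$.
\end{proof}

Write $\varphi=(\varphi^1,\varphi^2)$. By 3), compactness and Hurwitz's theorem, there is $N_0\geq1$ such that each equation $\varphi^2(\zeta)=c$ has at most $N_0$ solutions in $\overline\D$, counted with multiplicity. In the same way, for $0<r\leq1$ there is $0<\tau(r)\leq1$ such that
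\begin{equation}\label{eq-tau}
\text{for each }\varphi\in\Psi^u\text{ there is }0<\rho\leq r\text{ with }|\varphi^2-\varphi^2(0)|>\tau(r)\text{ on }\partial\D_\rho.
\end{equation}
We take the same $N_0$ and $\tau(r)$ for $\Psi^s$.

An \textit{unstable curve} is the composition of an element of $\Psi^u$ with an affine automorphism of $\C$. This class is invariant under $f$ and $f^{-1}$. \textit{Stable curves} are defined in the same way.

\begin{lemma}\label{le-unique}
Let $g$ and $g'$ be unstable curves.
\begin{itemize}
\item[1)] If $g(\zeta)=g'(\zeta')$ then the images of the germs of $g$ at $\zeta$ and of $g'$ at $\zeta'$ coincide.
\item[2)] Let $\varphi\in\Psi^u$, $0<r\leq1$ and let $U\subset\C$ be connected. If $\varphi(0)\in g(U)\subset B(\varphi(0),\tau(r))$ then $g(U)\subset\varphi(\D_r)$.
\end{itemize}
\end{lemma}
\begin{proof}
The two images in 1) are irreducible germs of curves. If they are different then $(\zeta,\zeta')$ is an isolated solution of $g=g'$. The curves $g,g'$ are limits of affine reparametrizations $g_j,g_j'$ of unstable manifolds of saddle points. By Rouch\'e's theorem, $g_j=g_j'$ has an isolated solution for large $j$. This is impossible: two such manifolds are disjoint or equal, so the set of solutions is empty or is a line.

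For 2), let $\rho$ be given by \eqref{eq-tau}. The set $g(U)$ avoids $\varphi(\partial\D_\rho)$, so $U\cap g^{-1}(\varphi(\D_\rho))$ is closed in $U$. It is non-empty, and it is open in $U$ by 1).
\end{proof}

The next lemma replaces transversality. It says that stable and unstable disks cross each other with a uniform margin.

\begin{lemma}\label{le-cross}
Let $0<r\leq1$. There exist $0<\eps\leq1$, $\rho_0>0$, $N\geq1$ and $C>0$ with the following properties. If $\varphi\in\Psi^u$ and $\psi\in\Psi^s$ satisfy $|\varphi(0)-\psi(0)|<\eps$, then there is $\rho\in[\rho_0,r]$ such that
\begin{itemize}
\item[1)] $|\psi(\xi)-\varphi(\zeta)|>2\eps$ on the boundary of the bidisk $\D_\rho^2$;
\item[2)] for $|b|\leq2\eps$, the equation $\psi(\xi)-\varphi(\zeta)=b$ has at least one and at most $N$ solutions in $\D_\rho^2$, counted with multiplicity;
\item[3)] for $|a|\leq\eps$ and $0<t\leq\eps/2$, the set of $\zeta\in\D_{\rho_0}$ such that $\varphi(\zeta)+a\in(\psi(\D_{\rho_0}))_t$ is covered by $N$ disks of radius $Ct^{1/N}$.
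\end{itemize}
\end{lemma}
\begin{proof}
Assume first that $\varphi(0)=\psi(0)$. As $\psi(\C)\subset K^+$, Lemma \ref{le-basic} implies that $(0,0)$ is an isolated zero of $\psi(\xi)-\varphi(\zeta)$. Choose $\rho\leq r$ such that it is the only zero in the closed bidisk. By Rouch\'e's theorem, 1) and 2) hold with this $\rho$, for all small $\eps$, on a fixed neighborhood of the pair $(\varphi,\psi)$. Finitely many such neighborhoods cover the compact set of pairs with the same base point. They also cover the pairs with sufficiently close base points. This gives 1) and 2).

Let $\zeta_j(b)$ be the second coordinates of the solutions in 2). The function $Q(b,\zeta):=\prod_j(\zeta-\zeta_j(b))$ is holomorphic and bounded by $2^N$ for $|b|<2\eps$ and $|\zeta|<1$. If $\zeta$ is as in 3) then $Q(b,\zeta)=0$ for some $b$ with $|b-a|<t$. By Cauchy's inequality $|Q(a,\zeta)|=O(t)$, so $\zeta$ is at distance $O(t^{1/N})$ from one of the points $\zeta_j(a)$.
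\end{proof}

In the sequel, $\eps_*$, $\rho_*$ and $N_*$ denote the constants $\eps$, $\rho_0$ and $N$ of this lemma for $r=1$.

\section{Structural varieties and the Julia set}\label{sec-julia}
This section contains the proof of Theorem \ref{th-julia}. We approximate $T^+$ and $T^-$ by large pieces of the stable and unstable manifolds of one saddle point. In Section \ref{subsec-count} we show that the intersections of these pieces carry asymptotically the whole mass of $T^+\wedge T^-$. In Section \ref{subsec-move} we follow them when the unstable manifold is moved.

Replacing $f$ by an iterate, we can assume that it has a saddle fixed point $p$. Set $u:=\varphi_p$ and $s:=\psi_p$, so that $f\circ u(\zeta)=u(\lambda_u\zeta)$ and $f^{-1}\circ s(\xi)=s(\lambda_s\xi)$. Consider the non-zero positive measures $\mu^u:=\ddc(G^+\circ u)$ and $\mu^s:=\ddc(G^-\circ s)$ on $\C$. Given continuous functions $\chi^u,\chi^s\geq0$ with compact support in $\C$, define
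$$\chi^u_n(\zeta):=\chi^u(\lambda_u^{-n}\zeta),\quad\chi^s_n(\xi):=\chi^s(\lambda_s^{-n}\xi),\quad\alpha_n:=d^{-n}u_*(\chi^u_n[\C]),\quad\beta_n:=d^{-n}s_*(\chi^s_n[\C]).$$
Put $c^u:=\int\chi^ud\mu^u$ and $c^s:=\int\chi^sd\mu^s$. By (H3),
\begin{equation}\label{eq-conv}
\alpha_n\to c^uT^-\quad\text{and}\quad\beta_n\to c^sT^+.
\end{equation}
If $\sigma$ is an affine automorphism of $\C^2$ and $h$ is a continuous function, we set
$$I_n(\sigma,h):=d^{-2n}\sum_{s(\xi)=\sigma(u(\zeta))}\chi^s_n(\xi)\chi^u_n(\zeta)h(s(\xi)),$$
where the sum is over the isolated solutions, counted with multiplicity.

Let $\nu$ be a compactly supported probability measure with smooth density, either on the group of translations or on the affine group. If $S$ is a current then $S_\nu:=\int\sigma_*S\,d\nu(\sigma)$ is a smooth form, and $S\mapsto S_\nu$ turns weak convergence into locally uniform convergence. Fix the linear part $A$ of $\sigma$, apply the area formula to the map $(\xi,\zeta)\mapsto s(\xi)-Au(\zeta)$, and integrate in $A$. This gives
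\begin{equation}\label{eq-area}
\langle\beta_n,h\,(\alpha_n)_\nu\rangle=\int I_n(\sigma,h)\,d\nu(\sigma).
\end{equation}
The same formula holds for any pair of curves.

\subsection{Counting homoclinic points}\label{subsec-count}

\begin{lemma}\label{le-lift}
Let $\varphi\in\Psi^u$ be based at a point $u(\zeta_0)$. Then $\varphi=u\circ\widehat\varphi$, where $\widehat\varphi$ is a non-constant entire function and $\widehat\varphi(0)=\zeta_0$. The oscillation of $\chi^u_n$ on $\widehat\varphi(\overline\D)$ tends to $0$ as $n\to\infty$, uniformly in $\varphi$. The same holds for $s$ and $\Psi^s$.
\end{lemma}
\begin{proof}
By Lemma \ref{le-basic}, $f^{-n}\circ\varphi$ converges locally uniformly to $p$. So for each $R$ and for $n$ large, $f^{-n}(\varphi(\D_R))$ lies in the local unstable manifold of $p$, which is an embedded disk. It follows that $\widehat\varphi:=u^{-1}\circ\varphi$ is well-defined and holomorphic.

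The set $E:=\lambda_u^{-n}\widehat\varphi(\overline\D)$ is connected and $\diam\, u(E)\leq2L\kappa^{-n}$. The map $u$ is injective on a compact neighborhood of $\supp\,\chi^u$. Hence, if $E$ meets $\supp\,\chi^u$, its diameter tends to $0$ uniformly in $\varphi$. We conclude by the uniform continuity of $\chi^u$.
\end{proof}

The weak convergence \eqref{eq-conv} gives no lower bound on the number of intersection points. The following estimate is a form of the geometric intersection of $T^+$ and $T^-$ discovered in \cite{BLS}, see also \cite{Duj04}. In our setting it has a direct proof.

\begin{proposition}\label{prop-count}
We have $\liminf_{n\to\infty}I_n(\id,1)\geq c^uc^s$.
\end{proposition}
\begin{proof}
We can assume that $c^u=c^s=1$ and work along a subsequence which realizes the lower limit. Fix $0<r_1<\rho_*$ and $0<t<\min(\eps_*,\tau(r_1)/2)$. Cover $J^*$ by finitely many balls $B_i'$ of radius $t/2$, and let $B_i$ be the concentric balls of radius $t$. Choose continuous functions $\theta_i\geq0$ with compact support in $B'_i$ such that $\sum\theta_i=1$ on $J^*$. We drop the index $i$ when a single ball is considered.

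\medskip\noindent\textit{Step 1: plaques.} Call \textit{plaque} a connected component $P$ of $u^{-1}(B)$ such that $u(P)$ contains a point $x\in J^*\cap B'$. Let $\varphi\in\Psi^u$ be based at $x$, and let $\rho\leq r_1$ be given by \eqref{eq-tau}. Then $\varphi(\partial\D_\rho)$ avoids $B$. The boundary of the open set $\widehat\varphi(\D_\rho)$ is contained in $\widehat\varphi(\partial\D_\rho)$, so $P\subset\widehat\varphi(\D_\rho)$. Therefore $u(P)$ is a closed analytic curve in $B$, contained in $\varphi(\overline\D_{r_1})$. Its area is bounded from above, and also from below by Lelong's inequality, uniformly in $P$.

By Bishop's theorem, the closure $\mathcal V^u$ of the set of currents $[u(P)]$ is a compact set of effective cycles of $B$. Each of them is supported in $\varphi(\overline\D_{r_1})$ for some $\varphi\in\Psi^u$ based in $\overline{B'}$. Define $\mathcal V^s$ in the same way. By Lemma \ref{le-cross}, if $V\in\mathcal V^u$, $V'\in\mathcal V^s$ and $a\in\C^2$ is small, then $V'$ and the translate $V+a$ have finite intersection. Proper intersections of cycles depend continuously on the cycles \cite[Section 12]{Chi}. So the function
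\begin{equation}\label{eq-cont}
(V,V',a)\mapsto\langle[V']\wedge[V+a],\theta\rangle
\end{equation}
is continuous on $\mathcal V^u\times\mathcal V^s\times\{|a|\leq a_0\}$ for some $a_0>0$.

Consider the positive closed current on $B$
$$\alpha'_n:=d^{-n}\sum_P\Big(\inf_P\chi^u_n\Big)[u(P)]=\int_{\mathcal V^u}[V]\,dm^u_n(V),$$
where the last equality defines the measure $m_n^u$. We have $\alpha'_n\leq\alpha_n$, so the mass of $m^u_n$ is bounded. After extraction, $m^u_n$ converges to a measure $m^u$, and $\alpha'_n$ converges to $\alpha':=\int[V]\,dm^u\leq T^-$. We define $\beta'_n$, $m^s_n$, $m^s$ and $\beta'\leq T^+$ in the same way. We do this for all the balls simultaneously.

The currents $\alpha'$ and $T^--\alpha'$ have continuous potentials. Indeed, their potentials are upper semicontinuous and their sum is continuous. The same is true for $\beta'$ and $T^+-\beta'$. All the wedge products below are therefore well-defined.

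\medskip\noindent\textit{Step 2: $\theta\,\beta'\wedge\alpha'=\theta\mu$.} By (H4), each point of $\supp\,\mu^u\cap u^{-1}(B')$ belongs to a plaque. Let $\eta>0$. For $n$ large, Lemma \ref{le-lift} gives
$$T^+\wedge\alpha'_n\geq d^{-n}u_*\big((\chi^u_n-\eta)^+\mu^u\big)\quad\text{on }B'.$$
The measure on the right is supported on $J^*$, and its total mass is $\int(\chi^u-\eta)^+d\mu^u$ because $G^+\circ f=dG^+$. We integrate $\theta_i$, sum over $i$, and let $n\to\infty$ and then $\eta\to0$. As $G^+$ is continuous, we obtain
$$\sum_i\langle T^+\wedge\alpha'_{(i)},\theta_i\rangle\geq1=\sum_i\langle\mu,\theta_i\rangle,$$
where $\alpha'_{(i)}$ is the current $\alpha'$ of the ball $B_i$. Since $T^+\wedge\alpha'_{(i)}\leq\mu$, this forces $\theta\,T^+\wedge(T^--\alpha')=0$ in each ball. By symmetry, $\theta\,(T^+-\beta')\wedge T^-=0$. The claim follows from
$$0\leq\mu-\beta'\wedge\alpha'\leq T^+\wedge(T^--\alpha')+(T^+-\beta')\wedge T^-.$$

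\noindent\textit{Step 3: conclusion.} Let $\nu$ be a smooth probability measure on the translations by vectors $|a|<a_0$. By the area formula,
$$\langle\beta',\theta\,\alpha'_\nu\rangle=\iiint\langle[V']\wedge[V+a],\theta\rangle\,dm^u(V)\,dm^s(V')\,d\nu(a).$$
Let the support of $\nu$ shrink to $0$. The left-hand side tends to $\langle\beta'\wedge\alpha',\theta\rangle$, since $\alpha'$ has a continuous potential. Using Step 2 and the continuity of \eqref{eq-cont}, we get
$$\langle\mu,\theta\rangle=\iint\langle[V']\wedge[V],\theta\rangle\,dm^u\,dm^s=\lim_{n\to\infty}\iint\langle[V']\wedge[V],\theta\rangle\,dm^u_n\,dm^s_n.$$
The last integral is at most $I_n(\id,\theta)$. Homoclinic points belong to $J^*$, so $\sum_iI_n(\id,\theta_i)=I_n(\id,1)$. Summing over $i$ gives the proposition.
\end{proof}

\subsection{Moving the unstable current}\label{subsec-move}

\begin{proof}[Proof of Theorem \ref{th-julia}]
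By symmetry it is enough to prove the first inclusion. Let $\eps$ be given by Lemma \ref{le-cross} for $r$, and let $R\geq1$ be such that $W^u_1\subset B(0,R)$. Let $\mathcal W$ be the set of affine maps $\sigma(w)=Aw+a$ with $|a|<\eps/2$ and $\|A-\id\|<\eps/(2R)$. They satisfy $|\sigma(w)-w|<\eps$ on $W^u_1$.

We reduce $\eps$ so that these maps are invertible and the closures in $\Pb^2$ of $K^+$ and of $\bigcup_{\sigma\in\overline{\mathcal W}}\sigma(K^-)$ do not meet at infinity. The measures $T^+\wedge\sigma_*T^-$, $\sigma\in\mathcal W$, are then supported in a fixed compact set. They form a structural variety in the sense of \cite{DS}, and they all have mass $1$ by B\'ezout's theorem. Fix a probability measure $\nu$ on the affine group whose density is smooth, positive on $\mathcal W$ and zero elsewhere. Then $T^+\wedge T^-_\nu$ is a probability measure.

\medskip\noindent\textit{Step 1: homoclinic points persist in small disks.} Set $\Phi_\sigma(\xi,\zeta):=s(\xi)-\sigma(u(\zeta))$ and $\Phi:=\Phi_\id$. Let $Y$ be a connected component of $\{|\Phi|<\eps\}$ which contains a zero $(\xi_0,\zeta_0)$ of $\Phi$. The point $x:=s(\xi_0)=u(\zeta_0)$ is in $J^*$. Choose $\varphi\in\Psi^u$ and $\psi\in\Psi^s$ based at $x$, and let $\rho\leq r$ be as in Lemma \ref{le-cross}. The set $O:=\widehat\psi(\D_\rho)\times\widehat\varphi(\D_\rho)$ is a bounded open neighborhood of $(\xi_0,\zeta_0)$. Its boundary is contained in the image of $\partial(\D_\rho^2)$ by $(\widehat\psi,\widehat\varphi)$, where $|\Phi|>2\eps$. Hence $Y\subset O$. This has three consequences.
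\begin{itemize}
\item[(a)] If $(\xi,\zeta)\in\overline Y$ then $s(\xi)\in W^s_r$ and $u(\zeta)\in W^u_r$.
\item[(b)] For $\sigma\in\mathcal W$, we have $|\Phi_\sigma-\Phi|<\eps=|\Phi|$ on $\partial Y$. As $Y$ is bounded, Rouch\'e's theorem shows that $\Phi_\sigma$ and $\Phi$ have the same finite number of zeros in $Y$.
\item[(c)] By Lemma \ref{le-lift}, the oscillations of $\chi^s_n(\xi)$ and $\chi^u_n(\zeta)$ on $Y$ tend to $0$, uniformly in $Y$.
\end{itemize}

\noindent\textit{Step 2: the measure $T^+\wedge T^-_\nu$ is carried by $W^s_r$.} Choose $\chi^u$ and $\chi^s$ with $c^u=c^s=1$. Let $h\colon\C^2\to[0,1]$ be continuous and equal to $1$ on $W^s_r$. For $\eta>0$, let $I_n^\eta$ be defined as $I_n$, with $(\chi^u-\eta)^+$ and $(\chi^s-\eta)^+$ in place of $\chi^u$ and $\chi^s$. The components $Y$ above are pairwise disjoint and contain all the zeros of $\Phi$. Summing over them, we deduce from (a), (b) and (c) that, for $n$ large,
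$$I_n(\sigma,h)\geq I^\eta_n(\id,1)\quad\text{for all }\sigma\in\mathcal W.$$
We integrate with respect to $\nu$ and use \eqref{eq-area}. The supports of $\beta_n$ and $(\alpha_n)_\nu$ meet in a fixed compact set, so we can pass to the limit in \eqref{eq-area} with \eqref{eq-conv}. Proposition \ref{prop-count} gives
$$\langle T^+\wedge T^-_\nu,h\rangle\geq\int(\chi^u-\eta)^+d\mu^u\int(\chi^s-\eta)^+d\mu^s.$$
The right-hand side tends to $1$ as $\eta\to0$. Since $h$ is arbitrary, the compact set $W^s_r$ has full measure.

\medskip\noindent\textit{Step 3: strict positivity.} We check, as in \cite[Section 2.2]{Taf}, that the form $T^-_\nu$ is strictly positive at each point $z\in(J^-)_{\eps/2}$. Write $T^-=\omega(w)\,dm(w)$, where $m$ is the trace measure and $\omega(w)$ is a non-zero semi-positive $(1,1)$-form. Let $\varrho(A,a)$ be the density of $\nu$. Then $T^-_\nu(z)$ is the integral of $\varrho(A,z-Aw)\,A_*\omega(w)$ in $(A,w)$, against a measure equivalent to $dA\otimes dm$.

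Choose $w_0\in J^-$ with $|z-w_0|<\eps/2$. The factor $\varrho(A,z-Aw)$ is positive for $(A,w)$ near $(\id,w_0)$, and this is a set of positive measure. Given $w$ and a vector $v\neq0$, the form $A_*\omega(w)$ is positive on $v$ for almost every $A$. So $T^-_\nu(z)$ is positive on $v$.

It follows that the support of $T^+\wedge T^-_\nu$ contains $J^+\cap(J^-)_{\eps/2}$. By Step 2 this set lies in $W^s_r$, which is the first inclusion with $\eps/2$ in place of $\eps$. In particular $J\subset W^s_r$ for every $r$. Since $W^s_r$ is within distance $Lr$ of $J^*$, we conclude that $J=J^*$.
\end{proof}

\section{Continua with small iterates}\label{sec-shadow}
For a sequence $y=(y_n)_{n\geq0}$ in $\C^2$ and $\delta>0$, let
$$S(y,\delta):=\{z\in\C^2\ |\ |f^n(z)-y_n|\leq\delta\text{ for all }n\geq0\}.$$
For a hyperbolic map, the part of this set which is close to $J$ lies in a single stable disk when $\delta$ is small and $y$ is an orbit in $J$. Near a tangency, different stable disks can follow the same orbit. We show that there are nevertheless few of them. We first count inside an unstable disk, and then transport the estimate along stable disks with Theorem \ref{th-julia}. From now on we use that $J=J^*$, so each point of $J$ is a base point.

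\begin{lemma}\label{le-leaf}
For each $\gamma>0$ there exist $\delta>0$ and $t_0>0$ such that, for all $\varphi\in\Psi^u$, all sequences $y$ and all $0<t\leq t_0$, the set $\varphi(\overline\D)\cap J\cap S(y,\delta)$ is covered by at most $t^{-\gamma}$ balls of radius $t$.
\end{lemma}
\begin{proof}
Choose $l\geq1$ such that $N_0\leq\kappa^{l\gamma/2}$. The maps $f^l\circ\varphi$ form a compact family. Since $f$ is injective, each of them takes a given value at most $N_0$ times on $\overline\D$. By compactness, if $\delta$ is small enough then for all $\varphi\in\Psi^u$ and $c\in\C^2$, the set
$$\{\zeta\in\overline\D\ |\ |f^l(\varphi(\zeta))-c|\leq\delta\}$$
is covered by $N_0$ disks $U$ so small that $\diam\,f^l(\varphi(U))<\tau(1)$. If $f^l(\varphi(U))$ contains a point of $J$, then by Lemma \ref{le-unique} it lies in $\varphi'(\D)$, where $\varphi'\in\Psi^u$ is based at this point. Thus $f^l(\varphi(\overline\D)\cap J)\cap\overline B(c,\delta)$ is covered by $N_0$ sets of the form $\varphi'(\overline\D)$.

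We apply this successively with $c=y_l,y_{2l},\ldots$ By induction, the image of $\varphi(\overline\D)\cap J\cap S(y,\delta)$ by $f^{jl}$ is covered by $N_0^j$ sets $\varphi'(\overline\D)$. Their preimages by $f^{jl}$ have diameter at most $2L\kappa^{-jl}$, and $N_0^j\leq(\kappa^{-jl})^{-\gamma/2}$. The lemma follows.
\end{proof}

The next lemma shows that stable disks depend on their base points in a H\"older way. It is the Harnack argument behind the $\lambda$-lemma \cite{MSS}, applied to a Weierstrass polynomial because the disks need not be graphs.

\begin{lemma}\label{le-holder}
There exist $0<r_2\leq1$ and $c,C,t_1>0$ such that, if $\psi,\psi'\in\Psi^s$ satisfy $|\psi(0)-\psi'(0)|\leq t$ with $0<t\leq t_1$, then $\psi'(\D_{r_2})\subset(\psi(\D_{\rho_*}))_{Ct^c}$.
\end{lemma}
\begin{proof}
Let $\tau:=\tau(\rho_*)$ and let $\rho\leq\rho_*$ be given by \eqref{eq-tau} for $\psi$. For $z=(z_1,z_2)\in B(\psi(0),\tau)$, define
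$$h(z):=\prod\big(z_1-\psi^1(\xi)\big),$$
where $\xi$ runs over the solutions of $\psi^2(\xi)=z_2$ in $\D_\rho$. There are between $1$ and $N_0$ factors. The function $h$ is holomorphic, $|h|$ is smaller than a constant $M$ independent of $\psi$, and the zeros of $h$ are the points of $\psi(\D_\rho)$ in this ball. Moreover, $\dist(z,\psi(\D_\rho))=O(|h(z)|^{1/N_0})$.

Take $t_1:=\tau/4$ and $r_2:=\tau/(8L)$, so that $\psi'(\D_{2r_2})\subset B(\psi(0),\tau/2)$. If $h\circ\psi'$ has a zero in $\D_{2r_2}$ then it vanishes identically by Lemma \ref{le-unique}, and we are done. Otherwise, $\log(M/|h\circ\psi'|)$ is a positive harmonic function on $\D_{2r_2}$. Since $h(\psi(0))=0$, we have $|h(\psi'(0))|=O(t)$. Harnack's inequality gives $|h\circ\psi'|=O(t^{1/3})$ on $\D_{r_2}$. The lemma holds with $c=1/(3N_0)$.
\end{proof}

\begin{proposition}\label{prop-cover}
For each $\gamma>0$ there exists $\delta>0$ with the following property. If $\dist(y_0,J)\leq\delta$ and $t>0$ is small enough, then $J^+\cap S(y,\delta)$ is covered by at most $t^{-\gamma}$ sets $(\psi(\D_{\rho_*}))_t$, with $\psi\in\Psi^s$ and $|\psi(0)-y_0|<\eps_*/2$.
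\end{proposition}
\begin{proof}
The constants are chosen in the following order. Let $\delta_1$ be given by Lemma \ref{le-leaf} for the exponent $c\gamma/2$, with $c$ as in Lemma \ref{le-holder}. Choose $0<r_3\leq1$ such that $4Lr_3<\min(\delta_1,\tau(r_2),\eps_*)$. Let $\eps_3$ be given by Lemma \ref{le-cross} for $r_3$, and choose $0<r_4\leq r_3$ with $2Lr_4<\eps_3$. Let $\eps_4$ be given by Theorem \ref{th-julia} for $r_4$. Finally, take $\delta>0$ with $4\delta<\min(\delta_1,\eps_3,\eps_4,\eps_*)$.

Fix $\varphi\in\Psi^u$ with $|\varphi(0)-y_0|\leq\delta$, and set $E:=\varphi(\overline\D_{r_3})\cap J\cap S(y,\delta_1)$. Let $z\in J^+\cap S(y,\delta)$. As $\dist(z,J)\leq2\delta$, Theorem \ref{th-julia} gives $\widetilde\psi\in\Psi^s$ with $z\in\widetilde\psi(\overline\D_{r_4})$. We have $|\widetilde\psi(0)-\varphi(0)|\leq Lr_4+2\delta<\eps_3$. By Lemma \ref{le-cross}, there is a point $w\in\widetilde\psi(\D_{r_3})\cap\varphi(\D_{r_3})$. It belongs to $J^+\cap J^-=J$, and $|f^n(w)-f^n(z)|\leq2Lr_3$ for all $n\geq0$. So $w\in E$. Since $\widetilde\psi(\overline\D_{r_3})\subset B(w,\tau(r_2))$, Lemma \ref{le-unique} shows that $z\in\psi'(\D_{r_2})$ for any $\psi'\in\Psi^s$ based at $w$.

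For $t'$ small, cover $E$ by at most $t'^{-c\gamma/2}$ balls of radius $t'$ which meet $E$. In each of them choose a point of $E$ and an element $\psi\in\Psi^s$ based at this point. These base points are within $Lr_3+\delta<\eps_*/2$ of $y_0$. By Lemma \ref{le-holder}, each point $z$ as above belongs to one of the sets $(\psi(\D_{\rho_*}))_t$ with $t:=C(2t')^c$. Their number is $O(t^{-\gamma/2})$.
\end{proof}

The second point below says that $f$ is continuum-wise expansive on $J$, in the sense of Kato \cite{Kat}.

\begin{corollary}\label{cor-continua}
There exists $\delta_0>0$ with the following properties.
\begin{itemize}
\item[1)] Let $\varphi\in\Psi^u$, $|a|\leq\delta_0$ and $y_n:=f^n(\varphi(0)+a)$. Then the set of $\zeta\in\D_{\rho_*}$ such that $\varphi(\zeta)+a\in J^+\cap S(y,\delta_0)$ is totally disconnected.
\item[2)] If $Z\subset J$ is connected and $\diam\,f^n(Z)\leq\delta_0$ for all $n\in\Z$, then $Z$ has at most one point.
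\end{itemize}
\end{corollary}
\begin{proof}
Take $\gamma:=1/(3N_*)$, and let $\delta_0<\eps_*/2$ be such that Proposition \ref{prop-cover} holds for $f$ and for $f^{-1}$. By Lemma \ref{le-cross}, the set in 1) is covered by $N_*t^{-\gamma}$ disks of radius $O(t^{1/N_*})$. The sum of the radii tends to $0$ with $t$, so this set contains no connected subset with two points.

For 2), we apply the proposition to the forward and to the backward orbit of a point of $Z$. Then $Z$ is covered by $t^{-2\gamma}$ sets of the form $(\psi(\D_{\rho_*}))_t\cap(\varphi(\D_{\rho_*}))_t$, with $|\varphi(0)-\psi(0)|<\eps_*$. A point in such a set is within $t$ of a point $\varphi(\zeta)\in(\psi(\D_{\rho_*}))_{2t}$, $\zeta\in\D_{\rho_*}$. By Lemma \ref{le-cross}, each of these sets is covered by $N_*$ balls of radius $O(t^{1/N_*})$. Again the sum of all the radii tends to $0$.
\end{proof}

\section{Fatou components and open questions}\label{sec-fatou}
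We now prove Theorem \ref{th-fatou}. The dissipative and the conservative cases need different arguments, both based on Corollary \ref{cor-continua}.

\subsection{Dissipative maps}
Assume that $|\Jac f|<1$. By (H2) we have $K\subset J^-$, so $K\cap J^+=J$. Let $\eps_0$ be given by Theorem \ref{th-julia} for $r=1$. Then $K\cap J_{\eps_0}\subset W^u_1$, and therefore
\begin{equation}\label{eq-repel}
\dist(f^{-n}(z),J)\leq L\kappa^{-n}\quad\text{for all }z\in K\cap J_{\eps_0}\text{ and }n\geq0.
\end{equation}
In particular, a point whose full orbit stays in $J_{\eps_0}$ belongs to $J$. In other words, $J$ is locally maximal.

\begin{proposition}\label{prop-nowander}
There exists $\eps_1>0$ such that, if $\dist(f^n(y),J)\leq\eps_1$ for all $n\geq0$, then $y\in J^+$.
\end{proposition}
\begin{proof}
Fix $0<\delta<\min(\delta_0/2,\eps_0,\tau(1))$ and $\rho:=\rho_*/2$. Given $y$ as in the statement, choose $\varphi\in\Psi^u$ with $|y-\varphi(0)|\leq\eps_1$ and set
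$$H(\zeta):=\varphi(\zeta)+y-\varphi(0),\qquad D(\zeta):=\sup_{n\geq0}|f^n(H(\zeta))-f^n(y)|.$$
We claim that the following holds if $\eps_1\leq\delta_0$ is small enough:
\begin{center}
if $Z\subset\overline\D_\rho$ is a continuum, $0\in Z$ and $D\leq\delta$ on $Z$, then $Z\subset\overline\D_{\rho/2}$ and $D\leq\delta/2$ on $Z$.
\end{center}
Suppose not. We then have a sequence of counterexamples $(y_k,\varphi_k,H_k,Z_k)$ with $\eps_1\to0$. We can assume that $\varphi_k\to\varphi$, hence $H_k\to\varphi$, and that $Z_k$ converges to a continuum $Z\ni0$. It satisfies $|f^n(\varphi(\zeta))-f^n(\varphi(0))|\leq\delta$ for all $\zeta\in Z$ and $n\geq0$. Write $f^n\circ\varphi(\zeta)=\varphi_n(\lambda_n\zeta)$. By \eqref{eq-tau} and since $\delta<\tau(1)$, the connected set $\lambda_nZ$ is contained in $\D$. As $|\lambda_n|\geq\kappa^n$, we get $Z=\{0\}$.

So, for $k$ large, $Z_k\subset\overline\D_{\rho/2}$ and it is the second conclusion which fails. There are times $n_k$ such that $f^{n_k}(H_k(Z_k))$ contains a point at distance more than $\delta/2$ from $f^{n_k}(y_k)$. Since $Z=\{0\}$, we have $n_k\to\infty$. Let $Z'$ be a Hausdorff limit of these sets. It is a continuum of diameter at least $\delta/2$, and all its forward and backward iterates stay within $\delta$ of an orbit of $J$. By local maximality $Z'\subset J$. This contradicts the second point of Corollary \ref{cor-continua} and proves the claim.

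The point $y$ is in $K^+$. Assume that it is in $\inte K^+$, and let $\Delta$ be the connected component of $\D_\rho\cap H^{-1}(\inte K^+)$ containing $0$. By equicontinuity, $D$ is continuous on $\Delta$. Let $\Delta'$ be the component of $\{\zeta\in\Delta\ |\ D(\zeta)<\delta\}$ containing $0$. The claim, applied to paths in $\Delta'$, shows that $D\leq\delta/2$ on $\Delta'$ and $\Delta'\subset\overline\D_{\rho/2}$. Hence $\Delta'$ is closed in $\Delta$, and $\Delta'=\Delta$.

It follows that $\Delta\Subset\D_\rho$, that $H(\partial\Delta)\subset J^+$ and that $D\leq\delta$ on $\partial\Delta$. By the first point of Corollary \ref{cor-continua}, $\partial\Delta$ is totally disconnected. This is absurd, since a totally disconnected compact set does not separate the plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-fatou}, 1)]
The set $F:=K\setminus J_{\eps_0/2}$ is a compact subset of $\inte K^+$. By \eqref{eq-repel}, $f^n(F)$ avoids $J_{\eps_0}$ for all large $n$. Cover $F$ by finitely many balls which are centered on $F$ and relatively compact in $\inte K^+$. By equicontinuity, we can choose them so small that all their forward images have diameter less than $\eps_0/4$. Let $U$ be their union.

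For $n$ large, $f^n(\overline U)$ is at distance at least $3\eps_0/4$ from $J$, and it is arbitrarily close to $K$. So it is arbitrarily close to $F$, and $f^n(U)\Subset U$. Thus $U$ is a trapping region for an iterate of $f$. It has finitely many components, and each of them is eventually mapped into one which is sent relatively compactly into itself by an iterate. Such a bounded domain is contained in the basin of a sink \cite{EH}. Hence $U$ is covered by the basins of finitely many sinks.

Let $y\in\inte K^+$. Its $\omega$-limit set is an invariant compact subset of $K$. If it avoided $F$, it would be contained in $J$ by local maximality. An iterate of $y$ would then be in $J^+$ by Proposition \ref{prop-nowander}, which is false. So the orbit of $y$ enters $U$, and $y$ is in one of the above basins. Conversely, basins of sinks are contained in $\inte K^+$.
\end{proof}

\subsection{Conservative maps}

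\begin{proof}[Proof of Theorem \ref{th-fatou}, 2)]
By (H2), it is enough to show that $\inte K$ is empty. Suppose that it has a component $\Omega$. Then $\partial\Omega\subset J$, again by (H2). As $f$ preserves the volume and $K$ is compact, $\Omega$ is periodic. We replace $f$ by an iterate and assume that $f(\Omega)=\Omega$.

We first recall why $\Omega$ is a rotation domain, cf. \cite{FM,BS2}. A limit value of $(f^n)_{n\in\Z}$ on $\Omega$ has a Jacobian of modulus $1$. It is therefore open, and takes its values in $\overline\Omega\cap\inte K=\Omega$. So the closure $\Gamma$ of $\{f^n\}$ is a compact group of automorphisms of $\Omega$. By H.~Cartan's theorem it is a Lie group, and it is infinite. Hence it contains a one-parameter subgroup $(g_t)$ with $g_1\neq\id$.

By the maximum principle, there exist $0<\delta\leq\delta_0$ and a sequence $(y_k)$ in $\Omega$ tending to $\partial\Omega$ such that $|g_1(y_k)-y_k|\geq\delta$. The function
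$$t\mapsto\sup_{n\in\Z}\diam\,f^n\big(\{g_{t'}(y_k)\ |\ 0\leq t'\leq t\}\big)$$
is continuous on $[0,1]$, because $\Gamma$ is compact. It vanishes at $0$, so it takes the value $\delta$. This gives a continuum $Z_k\subset\Gamma y_k$ of diameter at least $\delta/2$ whose iterates all have diameter at most $\delta$.

As $\Gamma$ is compact, the orbits $\Gamma y_k$ leave every compact subset of $\Omega$. A Hausdorff limit of $(Z_k)$ is therefore a non-trivial continuum in $\partial\Omega\subset J$ whose iterates have diameter at most $\delta_0$. This contradicts Corollary \ref{cor-continua}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-global}]
If $|\Jac f|=1$ then $J=K$ is the set of all points with bounded orbit, so it is locally maximal. The dissipative case was seen after \eqref{eq-repel}. In both cases, $K\setminus J$ is contained in the basins of the sinks. Non-wandering points belong to $K$, so the non-wandering set is $J^*\cup\mathcal S$.

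The forward orbit of a point of $J^+$ accumulates on $K\cap J^+=J$. By Theorem \ref{th-julia} it enters $W^s_1$, so the point lies on a stable curve. In the same way, a point of $J^-$ whose backward orbit accumulates on $J$ lies on an unstable curve. If the backward orbit does not accumulate on $J$, its limit set is an invariant compact subset of the basins. It is then contained in $\mathcal S$, and so is the point. The reverse inclusions follow from Lemma \ref{le-basic} and (H2).
\end{proof}

\subsection{Open questions}
Our proofs use the normality of both families $\Psi^u$ and $\Psi^s$, through Lemma \ref{le-cross}. For dissipative maps, one could hope that the unstable family is enough.

\begin{question}
Do Theorem \ref{th-fatou} and the equality $J=J^*$ hold when $|\Jac f|<1$ and only the family $\{\varphi_p\}$ is normal?
\end{question}

The H\"older estimate of Lemma \ref{le-holder} is enough to show that a set of small dimension cannot bound a domain, but it does not control the volume.

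\begin{question}
If $f$ is quasi-hyperbolic, do $J^+$ and $J^-$ have zero Lebesgue measure?
\end{question}

Finally, the argument of Section \ref{subsec-move} makes sense in any dimension, whereas Proposition \ref{prop-count} relies on potentials of $(1,1)$-currents.

\begin{question}
Let $f$ be a regular polynomial automorphism of $\C^k$ which is hyperbolic on the support of its equilibrium measure. Is this support equal to the intersection of the supports of the two Green currents whose product defines the measure?
\end{question}

\end{document}
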